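# Stability of complex and real hyperbolic space under Ricci flow without decay assumptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the normalized Ricci–DeTurck flow of any metric that is $C^0$-close to $\mathbb{CH}^m$ ($m\ge2$) or $\mathbb H^n$ ($n\geq3$) exists for all time and stays uniformly close. No decay at infinity is assumed, and the same constants work on every quotient. The flow becomes Einstein at the optimal rate $t^{-1/2}$. It converges to the symmetric metric whenever the perturbation tends to zero at infinity, however slowly. This answers Bamler's questions on long-time existence and on $\mathbb H^3$.

## 1. Introduction

Let $X$ be one of the following spaces, of real dimension $n$:

- $\mathbb{CH}^m$, $m\geq2$, with holomorphic sectional curvature $-4$. Put $\lambda=2m+2$ and $\rho=m$.
- $\mathbb H^n$, $n\geq3$, with curvature $-1$. Put $\lambda=n-1$ and $\rho=(n-1)/2$.

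Large balls in $X$ have volume comparable to $e^{2\rho r}$. Let $(M,\bar g)$ be any complete manifold with universal cover $X$, so that $\operatorname{Ric}(\bar g)=-\lambda\bar g$. We study the curvature-normalized Ricci–DeTurck flow

$$\partial_tg=-2(\operatorname{Ric}(g)+\lambda g)+\mathcal L_Wg,\qquad W^k=g^{ij}\big(\Gamma_{ij}^k(g)-\Gamma_{ij}^k(\bar g)\big).\tag{1}$$

For smooth initial data, let $\psi_t$ be the flow of $-W$. Then $\psi_t^*g_t$ solves the normalized Ricci flow $\partial_tg=-2(\operatorname{Ric}+\lambda g)$.

Norms, volumes and covariant derivatives refer to $\bar g$. **The constants $c,C,C_k>0$ depend only on $X$ and $k$.**

### Previous results

Wu [W] proved stability of $\mathbb{CH}^m$ for perturbations that are small in an exponentially weighted $C^{1+\eta}$ norm. He also proved stability of closed quotients in a $C^{1+\eta}$ neighborhood depending on the quotient. For $\mathbb H^n$, see Li–Yin [LY] and Schnürer–Schulze–Simon [SSS].

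The weakest hypotheses I know of are Bamler's. He proved pointed Cheeger–Gromov convergence on $X$ when $g_0-\bar g=h_1+h_2$ with

$$|h_1|<\frac{\varepsilon_1}{1+r},\qquad \|h_2\|_\infty+\|h_2\|_{L^q}<\varepsilon_2(q),\quad q<\infty$$

[B2, Theorem 1.2]. He also proved $C^0$-stability of finite-volume real hyperbolic manifolds, with a threshold depending on the manifold [B1]. Later work treats decaying perturbations [QSW, BGIM, KY] or a fixed finite-volume 3-manifold [JV].

On Einstein symmetric spaces of noncompact type with no real or complex hyperbolic factor, Bamler needs no decay [B2, Theorem 1.1]. That convergence statement fails for $\mathbb{CH}^m$ and for $\mathbb H^n$, $n\ge4$, because of the Einstein deformations of Biquard [Bi] and Graham–Lee [GL]. Bamler therefore asked [B2, Questions 1.5 and 1.6]:

- Does the flow exist for all time for every $C^0$-small perturbation, and under what assumptions does it converge to an Einstein metric?
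- Does his Theorem 1.1 hold for $\mathbb H^3$?

### New results

**Theorem 1.** *There is $\varepsilon=\varepsilon(X)>0$ with the following property. For every continuous metric $g_0$ on $M$ with $\|g_0-\bar g\|_\infty\le\varepsilon$, equation (1) has a solution for all $t\geq0$. It is unique among small solutions (defined in §2). Any two such solutions satisfy, for all $k$:*

*(a) $\|g_t-\bar g\|_\infty\le C\|g_0-\bar g\|_\infty$ for $t\geq0$;*

*(b) $\|g_t-g_t'\|_{C^k}\le C_k\|g_0-g_0'\|_\infty$ for $t\geq1$;*

*(c) $\|\partial_tg_t\|_{C^k}+\|\operatorname{Ric}(g_t)+\lambda g_t\|_{C^k}\le C_k\,t^{-1/2}\|g_0-\bar g\|_\infty$ for $t\geq1$.*

**Theorem 2.** *Let $g_t,g_t'$ be solutions as in Theorem 1, and suppose that*

$$\operatorname{vol}\{|g_0-g_0'|>\eta\}<\infty\quad\text{for every }\eta>0.$$

*Then $g_t-g_t'\to0$ in every $C^k$, uniformly on each set where the injectivity radius is bounded below. If $g_0-g_0'\in L^2$, then $\|g_t-g_t'\|_{L^2}\le Ce^{-ct}\|g_0-g_0'\|_{L^2}$, and the $C^k$ convergence is exponential.*

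Taking $g'=\bar g$ gives the following.

- On $X$, we have $g_t\to\bar g$ uniformly in every $C^k$ if $g_0-\bar g$ tends to zero at infinity, with no rate required. The same holds if $g_0-\bar g\in L^q$ for some $q<\infty$, with no bound on that norm. This contains the classes of perturbations of Wu and Bamler.
- Every finite-volume complex or real hyperbolic manifold covered by $X$, cusped or closed, is $C^0$-stable with a threshold depending only on the dimension. A threshold independent of the volume was hoped for in the introduction of [B1].

**Theorem 3.**

*(a) If $M=\mathbb H^3$, every solution in Theorem 1 converges to $\mathbb H^3$ in the pointed smooth Cheeger–Gromov sense, for any choice of base points.*

*(b) On each $X$ there are arbitrarily small smooth perturbations with $\liminf_{t\to\infty}t^{1/2}\|\operatorname{Ric}(g_t)+\lambda g_t\|_\infty>0$.*

*(c) On each $X$ there are arbitrarily small smooth perturbations for which neither $g_t$ nor $\psi_t^*g_t$ converges pointwise to a metric.*

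So the Cheeger–Gromov convergence in [B2, Theorem 1.1] does hold for $\mathbb H^3$. By (c), the diffeomorphisms realizing it cannot always be chosen to converge to a diffeomorphism.

### Method

The linearized flow does not decay in $L^\infty$, so the quadratic terms could accumulate over time. We write $X$ as a solvable group. The neutral directions are then tangent to a finite-dimensional family of exact stationary solutions, the "cusp deformations" of [B1, B2].

In coordinates adapted to this family, every nonlinear term is of one of three kinds: a horospherical derivative, a term with values in the damped directions, or a term quadratic in quantities that vanish on the family. The first two kinds decay exponentially under the linear flow. The third is controlled by a Carleson-type norm. The use of such norms is inspired by Koch–Lamm [KL] and by [B1].

Standard parabolic Schauder and interior estimates are used freely.

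## 2. Short-time estimates

By Shi's formula [Sh, Lemma 2.1], $h=g-\bar g$ satisfies

$$\partial_th=\nabla_i(g^{ij}\nabla_jh)+\mathsf Q(h)(\nabla h,\nabla h)+\mathsf R(h),\tag{2}$$

where $\mathsf Q,\mathsf R$ are smooth and $\mathsf R(h)=2\mathring Rh+O(|h|^2)$. The linearization is $\partial_th=-Lh$, with $L=\nabla^*\nabla-2\mathring R$. Explicitly,

$$\mathring Rh=h-(\operatorname{tr}h)\bar g\ \text{ on }\mathbb H^n,\qquad \mathring Rh=h-3h(J\cdot,J\cdot)-(\operatorname{tr}h)\bar g\ \text{ on }\mathbb{CH}^m.$$

In the complex case, $\mathring R=4$ on anti-Hermitian tensors and $\mathring R\le-2$ on Hermitian tensors.

Fix a small $\delta=\delta(X)>0$. A solution is *small* if it is continuous up to $t=0$, smooth for $t>0$, and satisfies $|h|\le\delta$. We use two standard facts due to Shi and Simon [Sh, Si]. The normalizing term has order zero and does not affect their proofs; see [SSS, §2 and Appendix A].

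- If $h_0$ is continuous and $\|h_0\|_\infty$ is small enough, a small solution exists on $[0,2]$ and $\|h_t\|_\infty\le C\|h_0\|_\infty$. It is smooth up to $t=0$ if $h_0$ is smooth.
- Small solutions satisfy $|\nabla^kh_t|\le C_k\min(t,1)^{-k/2}$.

In particular $W$ has a global flow. Moreover, the difference $H=g-g'$ of two small solutions solves a linear parabolic system whose coefficients have bounded derivatives for $t\ge\frac12$. Hence on $X$,

$$\|H_t\|_{C^k(B(p,1))}\le C_k\|H\|_{L^2(B(p,2)\times[t-1/2,\,t])},\qquad t\geq1.\tag{3}$$

**Lemma 4.** *For two small solutions on $M$ and every $p\in M$,*

$$\|H_t\|_{L^2(B(p,2))}\le Ce^{Ct}\|H_0\|_\infty,\qquad\|H_t\|_{L^2(M)}\le Ce^{Ct}\|H_0\|_{L^2(M)}.$$

*In particular, small solutions are determined by their initial data.*

*Proof.* We use a weight of the kind found in [DL]. Put $\Lambda^2=|\nabla h|^2+|\nabla h'|^2$ and $\omega=1+K(|h|^2+|h'|^2)$, where $K\delta\le1$. Then $1\le\omega\le2$ and $|\nabla\omega|\le C\Lambda$. By (2),

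$$\partial_tH=\nabla_i\big(g^{ij}\nabla_jH+O(\Lambda|H|)\big)+O\big(\Lambda|\nabla H|+(1+\Lambda^2)|H|\big),$$

$$\partial_t\omega\le\operatorname{div}(O(\Lambda))-K\Lambda^2+C,$$

with constants independent of $K$. For a compactly supported Lipschitz function $\phi$, integration by parts and Young's inequality give

$$\frac d{dt}\int\phi^2\omega|H|^2\le\int\phi^2\Big(-\tfrac12|\nabla H|^2+(C-K)\Lambda^2|H|^2\Big)+C\int(\phi^2+|\nabla\phi|^2)|H|^2.$$

Choose $K\geq C$, and then $\delta\le1/K$, and drop the first integral on the right. By approximation, the time-integrated inequality holds for $\phi=\min(1,e^{-2\rho(r-R)})\in L^2$, where $r=\operatorname{dist}(p,\cdot)$. Gronwall's lemma gives $\int\phi^2|H_t|^2\le Ce^{Ct}\int\phi^2|H_0|^2$. Take $R=2$, or let $R\to\infty$. ∎

## 3. The linearized operator

In §§3–5 we work on $X$.

### The solvable model

Identify $X$ with the Iwasawa group $S$ with a left-invariant metric, and write $o$ for the identity. The Lie algebra is an orthogonal sum $\mathfrak s=\mathbb Re_0\oplus\mathfrak v\oplus\mathfrak z$. In the real case, $\mathfrak v=\mathbb R^{n-1}$ and $\mathfrak z=0$, and all terms below involving $Z$ or $\tau$ are omitted. In the complex case, $\mathfrak v=\mathbb C^{m-1}$ and $\mathfrak z=\mathbb RZ$, with $Z=Je_0$. For $Y,Y'\in\mathfrak v$,

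$$[e_0,Y]=Y,\qquad[e_0,Z]=2Z,\qquad[Y,Y']=2\langle JY,Y'\rangle Z.$$

Koszul's formula gives $\nabla_{e_0}=0$ on left-invariant fields, and

$$\begin{aligned}&\nabla_Ye_0=-Y,&&\nabla_YY'=\langle Y,Y'\rangle e_0+\langle JY,Y'\rangle Z,&&\nabla_YZ=-JY,\\&\nabla_Ze_0=-2Z,&&\nabla_ZY=-JY,&&\nabla_ZZ=2e_0.\end{aligned}\tag{4}$$

Complete $e_0$ to an adapted orthonormal left-invariant frame $e_0,\dots,e_{n-1}$. The fields $e_i$ with $i\geq1$ are divergence free. In the complex case take $e_2=Je_1$ and $e_{n-1}=Z$. Then, as differential operators,

$$2Z=e_1e_2-e_2e_1.\tag{5}$$

Let $N=\exp(\mathfrak v\oplus\mathfrak z)$. We use the coordinates $z=\exp(x+\tau Z)\exp((\log y)e_0)$. The volume form is $y^{-2\rho-1}dx\,d\tau\,dy$, and $r=\operatorname{dist}(o,z)$ is given by the standard formula

$$4y^2\cosh^2r=(1+y^2+|x|^2)^2+4\tau^2.\tag{6}$$

Using the frame, we regard symmetric 2-tensors as functions with values in $E=\operatorname{Sym}^2\mathfrak s^*$. The fields $e_i$ and the scalar Laplacian $\Delta=\sum e_i^2-2\rho e_0$ act componentwise. We have $\nabla_{e_i}=e_i+\Gamma_i$, where the $\Gamma_i\in\operatorname{End}E$ are constant and skew, and $\Gamma_0=0$. Therefore

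$$L=-\Delta-2\sum_{i\geq1}\Gamma_ie_i+V,\qquad V=-\sum_{i\ge1}\Gamma_i^2-2\mathring R.\tag{7}$$

Let $E_0\subset E$ consist of the symmetric forms on $\mathfrak v$, extended by zero, that are trace free (real case) or anti-Hermitian (complex case). Let $\Pi$ and $\Pi^\perp$ be the orthogonal projections onto $E_0$ and $E_0^\perp$. The identification of $\ker V$ below is known [Bi, B2]; we include the computation.

**Lemma 5.** *The symmetric matrix $V$ is nonnegative, with kernel $E_0$. Moreover $\Pi\Gamma_i\Pi=0$ for $e_i\in\mathfrak v$.*

*Proof.* The last claim holds because, by (4), $\nabla_Y$ interchanges $\mathfrak v$ and $\mathfrak v^\perp$.

In the real case, $-\sum\Gamma_i^2$ is the difference of the Casimir operators of $\mathfrak{so}(n)$ and $\mathfrak{so}(n-1)$. On $\mathbb R\bar g$ we have $V=2\lambda$. The trace-free part of $E$ splits into the trace-free symmetric $j$-tensors on $\mathfrak v$, for $j=0,1,2$. On these, $V=2n-j(j+n-3)-2$, which equals $2n-2$, $n$ and $0$ respectively.

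In the complex case, $V$ preserves the Hermitian and anti-Hermitian tensors, and $V\geq4$ on the former. Identify the latter with complex quadratic forms in $\zeta_0,\dots,\zeta_{m-1}$, where $\zeta_0$ is the coordinate along $\mathbb Ce_0$. By (4), the $\Gamma_i$ are, up to sign,

$$\zeta_0\partial_l-\zeta_l\partial_0,\qquad\sqrt{-1}\,(\zeta_0\partial_l+\zeta_l\partial_0)\quad(l\geq1),\qquad\sqrt{-1}\Big(2\zeta_0\partial_0+\sum_{l\geq1}\zeta_l\partial_l\Big).$$

On forms of degree $j$ in $\zeta_0$, this gives

$$V=2\big[j(m+1-j)+(2-j)(j+1)\big]+(2+j)^2-8.$$

For $j=0,1,2$ the values are $0$, $2m+5$ and $4m+4$. ∎

### The spectral gap

**Lemma 6.** *Let $h$ be compactly supported. On every $M$, $(Lh,h)\geq c\|h\|_{H^1}^2$. On $X$, $(Lh,h)\geq\rho^2\|h\|_{L^2}^2$.*

*Proof.* View $h$ as a 1-form with values in $T^*M$. Put $(dh)_{ijk}=\nabla_ih_{jk}-\nabla_jh_{ik}$, with $|dh|^2=\frac12\sum(dh)_{ijk}^2$. In this proof $\|\cdot\|$ is the $L^2$ norm, and $\|h\|=1$. Koiso's formula [W, Lemma 3.1] reads

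$$\ell:=(Lh,h)=\|dh\|^2+\|\operatorname{div}h\|^2+\lambda-(\mathring Rh,h).\tag{8}$$

Hence $\ell\geq n-2$. Together with $\ell\geq\|\nabla h\|^2-C$, this proves the first claim.

For the second we use the method of Donnelly–Xavier [DX]; the real case is well known. Let $\nu=-e_0$. Then $\nabla\nu$ has eigenvalues $0,1,2$ on $\mathbb Re_0,\mathfrak v,\mathfrak z$. Integrating the divergence of $\frac12|h|^2\nu-h^2\nu$ gives

$$\int\big(\rho|h|^2-\langle h^2,\nabla\nu\rangle\big)=(\operatorname{div}h,h\nu)-(dh,\nu\wedge h).\tag{9}$$

In the real case the left side is at least $\rho-1\ge0$. In the complex case $L$ preserves types, so we may assume that $h$ is Hermitian or anti-Hermitian. Then $h^2$ commutes with $J$. The $J$-invariant part of $\nabla\nu$ is the identity, so the left side equals $\rho-1$.

Since $|\nu\wedge h|^2+|h\nu|^2=|h|^2$, we get $\|dh\|^2+\|\operatorname{div}h\|^2\geq(\rho-1)^2$. By (8), $\ell\geq\rho^2$ in the real case and $\ell\geq m^2+5$ in the Hermitian case.

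Now let $h=\alpha+\bar\alpha$ be anti-Hermitian, with $\alpha$ of type $(2,0)$. Denote the $J$-invariant and anti-invariant parts of a 2-form by $\pm$. Put

$$I_+=\|(dh)^+\|^2=2\|\nabla^{0,1}\alpha\|^2,\qquad I_-=\|(dh)^-\|^2+\|\operatorname{div}h\|^2.$$

The Ricci identity gives $\|\nabla^{1,0}\alpha\|^2-\|\nabla^{0,1}\alpha\|^2=2\lambda\|\alpha\|^2$. So $\|\nabla h\|^2=2I_++2\lambda$, and $\ell=2I_++4(m-1)$. By (8), also $\ell=I_++I_-+2(m-1)$. Thus

$$2I_-=\ell,\qquad2I_+=\ell-4(m-1).$$

Next,

$$|(\nu\wedge h)^+|^2=\tfrac12\big(|h|^2-|h\nu|^2+|hJ\nu|^2\big)=\tfrac12|h|^2,$$

and therefore $|(\nu\wedge h)^-|^2+|h\nu|^2=\frac12|h|^2$. Applying Cauchy–Schwarz to the two parts of (9) separately yields

$$2(m-1)\le\sqrt\ell+\sqrt{\ell-4(m-1)}.$$

The right side is strictly increasing in $\ell$ and equals $2(m-1)$ at $\ell=m^2$. Hence $\ell\geq m^2$. ∎

### Horospherical derivatives decay

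An *averaging operator* is an integral operator on $X$ whose kernel is nonnegative, depends only on distance, and has mass one. The scalar heat operators $P_t=e^{t\Delta}$ are examples. Any two averaging operators commute: the kernel of their product depends only on distance, and so is symmetric.

**Lemma 7.** *There are averaging operators $A_t$ such that, for $i\geq1$ and $F:X\to E$ with $F$ and $e_iF$ bounded,*

$$|e^{-tL}(e_iF)|\le Ct^{-1/2}e^{-ct}\,(A_t|F|^2)^{1/2}.$$

*Proof.* Let $K_t(p,z)\in\operatorname{End}E$ be the kernel of $e^{-tL}$ in the frame. It satisfies $K_t(sp,sz)=K_t(p,z)$ for $s\in S$. So it suffices to estimate

$$e^{-tL}(e_iF)(o)=-\int e_iK_t(o,z)\,F(z)\,dz,$$

where $e_i$ acts on $z$. Since $X$ is two-point homogeneous and $L$ is self-adjoint, $|K_t|$ and $|\nabla_pK_t|=|\nabla_zK_t|$ depend only on $t$ and the distance $r$. Let $\kappa_t(r)=|K_t|+|\nabla_zK_t|$.

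For $t\le1$ we have the standard Gaussian bound $\kappa_t(r)\le Ct^{-(n+1)/2}e^{-r^2/(Ct)}$ (see [B2, §2.4]). Its integral is at most $Ct^{-1/2}$, so Cauchy–Schwarz proves the claim for $t\le1$.

Let $t\geq1$ and $\beta=\rho-\frac1{16}$. We use Davies' weighted estimate. For an $L^2$ solution $f$ of $\partial_tf=-Lf$ and $\phi=e^{\beta\min(r,R)}$, Lemma 6 gives

$$\tfrac12\tfrac d{dt}\|\phi f\|_{L^2}^2=-(L(\phi f),\phi f)+\big\||\nabla\phi|f\big\|_{L^2}^2\le(\beta^2-\rho^2)\|\phi f\|_{L^2}^2.$$

Starting at time $\frac12$ and letting $R\to\infty$, we obtain $\|e^{\beta r}K_s(o,\cdot)\|_{L^2}\le Ce^{-cs}$ for $s\geq\frac12$. There are at least $ce^{2\rho r}$ disjoint unit balls centered on the sphere of radius $r$. Apply the interior estimate on each of them and sum. This gives

$$\kappa_t(r)\le Ce^{-ct}e^{-(\rho+\beta)r}.\tag{10}$$

Left invariance also gives

$$K_t(o,z\exp(se_i))=K_t(\exp(-s\operatorname{Ad}_ze_i),z).$$

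Put $\varrho=1+y+|x|+|\tau|^{1/2}$. The bracket relations show that $|\operatorname{Ad}_ze_i|\le Cy\varrho$ for $i\geq1$. Differentiating either side of the identity at $s=0$, we find

$$|e_iK_t(o,z)|\le C\min(1,y\varrho)\,\kappa_t(r)\le C(y\varrho)^{1/4}\kappa_t(r).$$

By (6), $e^{-r}\le Cy/\varrho^2$. With (10), it follows that

$$\begin{aligned}\int|e_iK_t(o,z)|^2e^{(2\rho+1/8)r}dz&\le Ce^{-2ct}\int(y\varrho)^{1/2}e^{-(2\rho-1/4)r}dz\\&\le Ce^{-2ct}\int y^{-3/4}\varrho^{1-4\rho}\,dx\,d\tau\,dy.\end{aligned}$$

The region $R\le\varrho\le2R$ contributes $O(R^{5/4-2\rho})$ to the last integral. Since $\varrho\ge1$ and $2\rho\geq2$, the integral is finite. Now apply Cauchy–Schwarz, taking the kernel of $A_t$ proportional to the integrable function $e^{-(2\rho+1/8)r}$. ∎

## 4. A linear estimate that is uniform in time

For a function $\varphi$ on $X\times[0,\infty)$, extended by zero to $t<0$, put

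$$G\varphi(t)=\int_0^tP_{t-s}\varphi(s)\,ds,\qquad\|\varphi\|_{(j)}=\|\varphi\|_\infty+\big\|G(|\varphi|^j)\big\|_\infty^{1/j}\quad(j=1,2).$$

Then

$$\|\varphi\varphi'\|_{(1)}\le\|\varphi\|_{(2)}\|\varphi'\|_{(2)},\qquad\|\varphi\|_{(2)}\le2\|\varphi\|_{(1)}.\tag{11}$$

Averaging operators commute with $G$, and time shifts do not increase $\|G(|\varphi|^2)\|_\infty$. So, by Minkowski's inequality, for any averaging operators $A_s$ and any $b\geq0$,

$$\Big\|\int_0^tb(s)\big(A_s|\varphi(t-s)|^2\big)^{1/2}ds\Big\|_{(2)}\le\|b\|_{L^1}\|\varphi\|_{(2)}.\tag{12}$$

Let $\Omega_R(p,t)=B(p,R)\times\big((t-R,t+R)\cap[0,\infty)\big)$. Averaging over balls and time shifts gives, in the same way,

$$\big\|(p,t)\mapsto\|\varphi\|_{L^2(\Omega_3(p,t))}\big\|_{(2)}\le C\|\varphi\|_{(2)}.\tag{13}$$

From now on $\alpha=\frac12$. Using parabolic Hölder norms of the frame components, define the *functions*

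$$|f|_\alpha(p,t)=\|f\|_{C^\alpha(\Omega_1(p,t))},\qquad[U](p,t)=\inf_{a\in E_0}\|U-a\|_{C^{2+\alpha}(\Omega_1(p,t))}.$$

Let $\mathcal X$ be the space of $E$-valued functions for which

$$\|U\|_{\mathcal X}=\|U\|_\infty+\|[U]\|_{(2)}$$

is finite. This norm controls the uniform $C^{2+\alpha}$ norm, and $\mathcal X$ is complete by Fatou's lemma.

Let $\mathcal Y$ be the space of functions that can be written as

$$\Theta=\sum_{i\geq1}e_iF_i+f+q,\qquad f\text{ with values in }E_0^\perp.$$

The norm $\|\Theta\|_{\mathcal Y}$ is the infimum, over all such decompositions, of

$$\sum_{i\ge1}\big\||F_i|_\alpha+|e_iF_i|_\alpha\big\|_{(2)}+\big\||f|_\alpha\big\|_{(2)}+\big\||q|_\alpha\big\|_{(1)}.$$

Solutions of linear equations below are the unique ones that are bounded on finite time intervals.

**Proposition 8.** *The solution of $(\partial_t+L)U=\Theta$, $U(0)=U_0$, satisfies*

$$\|U\|_{\mathcal X}\le C\big(\|U_0\|_{C^{2+\alpha}}+\|\Theta\|_{\mathcal Y}\big).$$

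*Proof.* Normalize so that $U_0$ and a chosen decomposition of $\Theta$ have norm at most one. By (11) we may move $\Pi^\perp q$ into $f$, so assume that $q$ takes values in $E_0$. We split $U=v+w+\tilde w$.

*Step 1: the neutral part.* Let $v=P_t\Pi U_0+Gq$, which takes values in $E_0$. Then $|v|\le C$, and Schauder estimates bound $v$ in $C^{2+\alpha}$. Write $Dv=(e_iv)_{i\geq0}$. We have

$$(\partial_t-\Delta)|v|^2=-2|Dv|^2+2\langle v,q\rangle.$$

By Duhamel's formula,

$$2G(|Dv|^2)\le P_t|\Pi U_0|^2+2\|v\|_\infty G|q|\le C.$$

Thus $\|Dv\|_{(2)}\le C$.

*Step 2: the damped part.* Put $\tilde f=f+2\sum_{e_i\in\mathfrak v}\Gamma_ie_iv$. By Lemma 5 it takes values in $E_0^\perp$, and $\|\tilde f\|_{(2)}\le C$. Solve

$$(\partial_t-\Delta+V)w=\tilde f,\qquad w(0)=\Pi^\perp U_0.$$

The semigroup of this equation is $e^{-tV}P_t$, and $V\geq c$ on $E_0^\perp$. Hence

$$|w(t)|\le Ce^{-ct}+\int_0^te^{-cs}\big(P_s|\tilde f(t-s)|^2\big)^{1/2}ds.$$

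By (12), $\|w\|_{(2)}\le C$. Schauder estimates also bound $Dw$.

*Step 3: the remainder.* By (7), $\tilde w=U-v-w$ vanishes at $t=0$ and solves

$$(\partial_t+L)\tilde w=\sum_{i\geq1}e_i(F_i+2\Gamma_iw)+2\Gamma_{n-1}Zv.$$

The last term occurs only in the complex case. By (5) it equals $e_1(\Gamma_{n-1}e_2v)-e_2(\Gamma_{n-1}e_1v)$. So the right side has the form $\sum_{i\geq1}e_i\tilde F_i$, with $\|\tilde F_i\|_{(2)}\le C$. Duhamel's formula, Lemma 7 and (12) give $\|\tilde w\|_{(2)}\le C$.

*Step 4: derivatives.* We now know that $|U|\le C$. Schauder estimates give $[U]\le C$ everywhere, which accounts for the times $t\le2$.

Let $t>2$, and write $\Omega_R=\Omega_R(p,t)$. Constants $a\in E_0$ satisfy $La=0$. The interior Schauder estimate for $U-a$ therefore gives

$$[U](p,t)\le C\inf_{a\in E_0}\|U-a\|_{L^2(\Omega_2)}+C\|\Theta\|_{C^\alpha(\Omega_2)}.$$

The last norm is at most $C\||\Theta|_\alpha\|_{L^2(\Omega_3)}$. Indeed, any two nearby points of $\Omega_2$ lie in $\Omega_1(p',t')$ for a set of $(p',t')\in\Omega_3$ of measure at least $c$.

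Let $\bar v(s)$ be the mean of $v(s)$ against a fixed bump function in $B(p,2)$. The equation for $v$ gives $|\bar v'|\le C\int_{B(p,2)}(|Dv|+|q|)$. Combining this with the Poincaré inequality on $B(p,2)$ yields

$$\inf_{a\in E_0}\|v-a\|_{L^2(\Omega_2)}\le C\big\||Dv|+|q|\big\|_{L^2(\Omega_2)}.$$

Consequently

$$[U](p,t)\le C\big\||Dv|+|q|+|w|+|\tilde w|+|\Theta|_\alpha\big\|_{L^2(\Omega_3)}.$$

Each of the five functions has $(2)$-norm at most $C$. So (13) completes the proof. ∎

## 5. The structure of the nonlinearity

### Stationary solutions

Regard $a\in E_0$ as a symmetric endomorphism of $\mathfrak v$. For $\sigma>0$, consider the linear map that fixes $e_0$, equals $\sigma e^{a/2}$ on $\mathfrak v$, and equals $\sigma^2$ on $\mathfrak z$. It is an automorphism of $\mathfrak s$; in the complex case this follows from $e^{a/2}Je^{a/2}=J$. The corresponding automorphism $T$ of $S$ preserves $N$ and the function $y$.

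The metric $T^*\bar g$ is left invariant and Einstein. Computing with (4) in its orthonormal frame $T^{-1}e_i$, we find

$$W(T^*\bar g)=\big(2\rho-\sigma^{-2}\operatorname{tr}_{\mathfrak v}e^{-a}-2\sigma^{-4}\dim\mathfrak z\big)e_0.$$

This vanishes for a unique $\sigma=\sigma(a)$, which is smooth in $a$ and equals $1+O(|a|^2)$. Denote the resulting automorphism by $T_a$, and put $\Phi(a)=T_a^*\bar g\in E$. Each $\Phi(a)$ is a stationary solution of (1), and $\Phi(a)=\bar g+a+O(|a|^2)$.

### Adapted coordinates

For positive definite $g\in E$, let $g_{\mathfrak v}$ be its restriction to $\mathfrak v$. Define

$$\pi(g)=\frac{g_{\mathfrak v}}{(\det g_{\mathfrak v})^{1/(n-1)}}\ \ \text{(real case)},\qquad\pi(g)=g_{\mathfrak v}\big(-(g_{\mathfrak v}^{-1}J)^2\big)^{1/2}\ \ \text{(complex case)}.$$

The second formula is the usual construction of a metric compatible with a symplectic form. It gives a positive symmetric matrix with $J\pi J^{-1}=\pi^{-1}$. In both cases $u(g):=\log\pi(g)$ lies in $E_0$ and is unchanged when $g_{\mathfrak v}$ is rescaled. Directly from the formulas,

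$$du_{\bar g}=\Pi,\qquad\pi(T_a^*g)=e^{a/2}\pi(g)e^{a/2},\qquad u(\Phi(a))=a.\tag{14}$$

Set

$$\Psi(g)=u(g)+\Pi^\perp\big(g-\Phi(u(g))\big).$$

Then $d\Psi_{\bar g}=\mathrm{id}$, $\Pi\Psi=u$ and $\Psi(\Phi(a))=a$. Near $\bar g$ we use $U=\Psi(g)$ as the unknown. Equation (1) becomes

$$(\partial_t+L)U=\mathcal N(U).\tag{15}$$

Write

$$a=\Pi U,\qquad\xi_1=\big(\Pi^\perp U,(e_iU)_{i\geq0}\big),\qquad\xi=\xi(U)=\big(\xi_1,(e_ie_jU)_{i\geq j\geq0}\big).$$

The pair $(a,\xi)$ is a system of coordinates for the 2-jet of $U$.

**Proposition 9.** *There are smooth coefficient functions with $\mathsf A_i(0)=0$, $\mathsf B(0)=0$ and $\Pi\mathsf B=0$ such that*

$$\mathcal N(U)=\sum_{i\geq1}e_i\big(\mathsf A_i(a)\xi_1\big)+\mathsf B(a)\xi+\mathsf C(a,\xi)(\xi,\xi).$$

*Proof.* By left invariance, the equation has the form $\partial_tU=\mathcal F(a,\xi)$, with $\mathcal F$ smooth. Since $\Phi(a)$ is stationary, $\mathcal F(a,0)=0$. By Taylor's formula,

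$$\mathcal F(a,\xi)=\mathcal D(a)\xi+\mathsf C_0(a,\xi)(\xi,\xi).$$

Here $U'\mapsto\mathcal D(a)\xi(U')$ is the linearization at the constant solution $a$. In particular $\mathcal D(0)\xi(U)=-LU$. Put $\mathsf B(a)=\Pi^\perp(\mathcal D(a)-\mathcal D(0))$. It remains to treat $\Pi(\mathcal D(a)-\mathcal D(0))\xi$. There are two cancellations.

*(i) The coefficients of $\Pi^\perp U$, $e_0U$ and $e_0e_0U$ vanish.*

For functions of $y$ alone, these entries of $\xi$ are arbitrary and all other entries are zero. So it suffices to show that, for $U'=U'(y)$ and every constant $a$,

$$\Pi\mathcal D(a)\xi(U')=\Delta\Pi U',\tag{16}$$

since the right side does not depend on $a$.

First let $Y=\sum Y^j(y)e_j$ be an $N$-invariant vector field. By (4), $\mathcal L_Y\bar g$ restricts to $-2Y^0\bar g$ on $\mathfrak v$. Hence

$$\Pi\mathcal L_Y\bar g=0.\tag{17}$$

Write the variation of the metric $\Phi(a)$ that corresponds to $U'$ as $T_a^*\gamma$, with $\gamma=\gamma(y)$. The linearization of $-2(\operatorname{Ric}+\lambda g)$ at $\bar g$ sends $\gamma$ to $-L\gamma-\mathcal L_{DW_{\bar g}(\gamma)}\bar g$. The Ricci tensor is natural under $T_a$, and $W(\Phi(a))=0$. So the linearization of the right side of (1) at $\Phi(a)$ sends $T_a^*\gamma$ to

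$$T_a^*(-L\gamma+\mathcal L_Y\bar g)$$

for some $N$-invariant field $Y$.

By (14), $u(T_a^*g)$ is a function of $u(g)$. Differentiating at $\bar g$ shows that $du_{\Phi(a)}\circ T_a^*=\mathsf M_a\Pi$ for a constant $\mathsf M_a\in\operatorname{End}E_0$. In particular $\Pi U'=\mathsf M_a\Pi\gamma$. Using (17), (7) and $\Pi V=0$, we obtain

$$\Pi\mathcal D(a)\xi(U')=\mathsf M_a\Pi(-L\gamma+\mathcal L_Y\bar g)=\mathsf M_a\Delta\Pi\gamma=\Delta\Pi U'.$$

This proves (16).

*(ii) The coefficient of $e_i\Pi U$ vanishes for $e_i\in\mathfrak v$.*

Let $\iota$ be the isometric automorphism of $S$ that is $-1$ on $\mathfrak v$ and $+1$ on $\mathfrak v^\perp$. Its action on $E$ fixes $E_0$ pointwise, fixes each $\Phi(a)$, and commutes with $\Psi$. So on $E_0$-valued functions, the operator $U'\mapsto\Pi\mathcal D(a)\xi(U')$ commutes with composition with $\iota$. Conjugation by $\iota$ multiplies each of the linearly independent operators $e_i$ and $e_ie_j$ ($i\geq j$) by a sign. For $e_i\in\mathfrak v$ the sign is $-1$, so the corresponding coefficient is zero.

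By (i), (ii) and (5), the expression $\Pi(\mathcal D(a)-\mathcal D(0))\xi$ is a sum of terms $\mathsf A_i(a)e_i\xi_1$, with $i\geq1$ and $\mathsf A_i(0)=0$. Finally,

$$\mathsf A_i(a)e_i\xi_1=e_i\big(\mathsf A_i(a)\xi_1\big)-d\mathsf A_i|_a(e_ia)\,\xi_1,$$

and the last term is quadratic in $\xi$. ∎

Subtracting a constant in $E_0$ from $U$ does not change $\xi(U)$. Therefore $|\xi|_\alpha+|e_i\xi_1|_\alpha\le C[U]$. Also, the $C^{2+\alpha}$ norm of $a$ is at most $C\|U\|_{\mathcal X}$.

Let $U$ be small in $\mathcal X$, and vary it in a direction $U'\in\mathcal X$. The variations of $\mathsf A_i(a)\xi_1$, $e_i(\mathsf A_i(a)\xi_1)$ and $\mathsf B(a)\xi$ have $|\cdot|_\alpha$ at most

$$C\big(\|U'\|_{\mathcal X}[U]+\|U\|_{\mathcal X}[U']\big).$$

The variation of $\mathsf C(a,\xi)(\xi,\xi)$ has $|\cdot|_\alpha$ at most

$$C\big(\|U'\|_{\mathcal X}[U]^2+[U][U']\big).$$

Now use (11), and integrate along segments. For $U,U_1,U_2$ in a small ball of $\mathcal X$, we get

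$$\begin{aligned}\|D\mathcal N(U)U'\|_{\mathcal Y}&\le C\|U\|_{\mathcal X}\|U'\|_{\mathcal X},\\ \|\mathcal N(U_1)-\mathcal N(U_2)\|_{\mathcal Y}&\le C(\|U_1\|_{\mathcal X}+\|U_2\|_{\mathcal X})\|U_1-U_2\|_{\mathcal X}.\end{aligned}\tag{18}$$

## 6. Proofs of the theorems

### Proof of Theorem 1

It suffices to treat $M=X$. Indeed, by Lemma 4, the solution starting from a lifted metric is invariant under deck transformations.

*Existence, (a) and (b).* Let $U_0$ be small in $C^{2+\alpha}$. Send $U$ to the solution $\hat U$ of $(\partial_t+L)\hat U=\mathcal N(U)$ with $\hat U(0)=U_0$. By Proposition 8 and (18), this map is a contraction of a small ball in $\mathcal X$. Its fixed point is a global solution of (15), smooth for $t>0$. Any two such solutions satisfy

$$\|U\|_{\mathcal X}\le C\|U_0\|_{C^{2+\alpha}},\qquad\|U-U'\|_{\mathcal X}\le C\|U_0-U_0'\|_{C^{2+\alpha}}.\tag{19}$$

Now let $\varepsilon_0=\|g_0-\bar g\|_\infty\le\varepsilon$, and take the short-time solution on $[0,2]$. Lemma 4 and (3) prove (b) for $1\le t\le2$. In particular $U_0=\Psi(g_1)$ has $C^{2+\alpha}$ norm at most $C\varepsilon_0$.

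By Lemma 4, $\Psi^{-1}(U(t-1))$ agrees with $g_t$ on $[1,2]$. It therefore extends $g_t$ to a small solution for all time. Statements (a) and (b) follow from (19) and (3).

*Decay of $\partial_tg$.* Fix $t_0\geq8$. Let $\chi(t)=\chi_0(t/t_0)$, where $\chi_0$ is a fixed smooth function equal to $0$ on $[0,\frac12]$ and to $1$ on $[1,\infty)$. Put $\dot U=\partial_tU$. Then

$$(\partial_t+L)(\chi\dot U)=D\mathcal N(U)(\chi\dot U)+\chi'\dot U.$$

We first check that $\chi\dot U\in\mathcal X$. The function $\dot U$ solves the linearized equation. Interior estimates therefore bound the $C^{2+\alpha}(\Omega_1)$ norm of $\chi\dot U$ by $C\|\dot U\|_{L^2(\Omega_2)}$. Since $|\dot U|\le C[U]$, the claim follows from (13).

Next, $|\chi'\dot U|_\alpha\le Ct_0^{-1}\mathbf 1_{\{t\le t_0+1\}}[U]$, and $\|\mathbf 1_{\{t\le t_0+1\}}\|_{(2)}\le Ct_0^{1/2}$. We treat $\chi'\dot U$ as a term of type $q$. By (11),

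$$\|\chi'\dot U\|_{\mathcal Y}\le Ct_0^{-1/2}\|U\|_{\mathcal X}.\tag{20}$$

Apply Proposition 8, and absorb the $D\mathcal N$ term using (18). The result is

$$\|\chi\dot U\|_{\mathcal X}\le Ct_0^{-1/2}\|U\|_{\mathcal X}.\tag{21}$$

With interior estimates for the linearized equation, and (b) for bounded times, this gives $\|\partial_tg\|_{C^k}\le C_k\varepsilon_0t^{-1/2}$ for $t\geq1$.

*Decay of $\operatorname{Ric}+\lambda g$.* The operator $\operatorname{div}_g-\frac12d\operatorname{tr}_g$ annihilates $\operatorname{Ric}(g)+\lambda g$. Applying it to (1) gives

$$\Delta_gW+\operatorname{Ric}_g(W)=\Xi,\qquad\|\Xi\|_{C^k}\le C_k\varepsilon_0t^{-1/2}.$$

By (b), for $t\geq1$ the field $W$ is bounded and $\operatorname{Ric}(g)\le-\frac\lambda2g$. Hence

$$\tfrac12\Delta_g|W|_g^2\geq\tfrac\lambda2|W|_g^2-|\Xi|_g|W|_g.$$

The Omori–Yau maximum principle gives $\|W\|_\infty\le C\|\Xi\|_\infty$. Elliptic estimates then give

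$$\|W\|_{C^k}\le C_k\varepsilon_0t^{-1/2}.\tag{22}$$

Now (c) follows from (1). ∎

### Proof of Theorem 2

Let $H=g-g'$, and suppose first that $H_0\in L^2$. By Lemma 4, $\|H_t\|_{L^2}\le Ce^{Ct}\|H_0\|_{L^2}$. For $t\geq1$, both metrics are $C\varepsilon$-close to $\bar g$ in $C^1$. So (2) gives

$$(\partial_t+L)H=\operatorname{div}b_1+b_2,\qquad|b_1|+|b_2|\le C\varepsilon(|H|+|\nabla H|).$$

Test this against $\phi^2H$, where $\phi$ is a cutoff function. After decreasing $\varepsilon(X)$, the first part of Lemma 6 yields

$$\frac d{dt}\|\phi H\|_{L^2}^2\le-c\|\phi H\|_{L^2}^2+C\big\||\nabla\phi|H\big\|_{L^2}^2.$$

Let $\phi\to1$ with $\|\nabla\phi\|_\infty\to0$. This proves the exponential decay in $L^2$.

Where the injectivity radius is bounded below, the covering map has bounded multiplicity on balls of radius 2. There, (3) gives exponential decay in every $C^k$.

In general, fix $\eta>0$ and set

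$$g_0''=g_0'+\min(1,\eta/|H_0|)\,H_0.$$

This metric is continuous, and by convexity it is $\varepsilon$-close to $\bar g$. Since $\|g_0''-g_0'\|_\infty\le\eta$, Theorem 1(b) gives $\|g_t''-g_t'\|_{C^k}\le C_k\eta$ for $t\geq1$.

The tensor $g_0-g_0''$ is bounded and vanishes outside a set of finite volume, so it lies in $L^2$. Hence $g_t-g_t''\to0$ by the first case. On the sets in question, $\limsup_{t\to\infty}\|H_t\|_{C^k}\le C_k\eta$. Let $\eta\to0$. ∎

### Proof of Theorem 3

(a) Take $t_j\to\infty$ and any base points, and move the base points to $o$ by isometries of $\bar g$. By Theorem 1, a subsequence of the resulting metrics converges in $C^\infty_{\rm loc}$ to a complete metric on $\mathbb R^3$ with $\operatorname{Ric}=-2g$. In dimension three such a metric has curvature $-1$. So every subsequential limit is isometric to $\mathbb H^3$.

For (b) and (c), fix a unit vector $B\in E_0$ and a smooth function $\varphi$ on $\mathbb R$ that is bounded together with all its derivatives. For small $\eta>0$, put

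$$g_0=\Phi\big(\eta\,\varphi(\log y)B\big).$$

By uniqueness, $g_t$ is invariant under $N$ and $\iota$. The data $U_0=\eta\varphi(\log y)B$ are small in $C^{2+\alpha}$, so the fixed-point construction applies from time $0$.

By (7), the linear solution with these data is $U^{\rm lin}=\eta\varphi_t(\log y)B$, where

$$\varphi_t(s)=(4\pi t)^{-1/2}\int_{\mathbb R}e^{-\varsigma^2/4t}\varphi(s-2\rho t+\varsigma)\,d\varsigma.$$

Proposition 8 and (18) give $\|U-U^{\rm lin}\|_{\mathcal X}\le C\eta^2$. Moreover,

$$(\partial_t+L)\big(\chi\,\partial_t(U-U^{\rm lin})\big)=D\mathcal N(U)(\chi\dot U)+\chi'\partial_t(U-U^{\rm lin}).$$

Estimate the first term on the right by (18) and (21), and the second as in (20). Proposition 8 then shows that, for $t\geq8$,

$$|U-U^{\rm lin}|\le C\eta^2,\qquad|\partial_t(U-U^{\rm lin})|\le C\eta^2t^{-1/2}.\tag{23}$$

(b) Take $\varphi=\tanh$. At $s=2\rho t$ we have $\varphi_t''=0$ and $\varphi_t'\geq ct^{-1/2}$. Since $\partial_t\varphi_t=\varphi_t''-2\rho\varphi_t'$, (23) gives $\|\partial_tu(g_t)\|_\infty\geq c\eta t^{-1/2}$ for small $\eta$. On the other hand,

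$$\partial_tu(g)=-2\,du_g(\operatorname{Ric}+\lambda g)+du_g(\mathcal L_Wg).$$

By (17) and (22), the last term is bounded by $C\|g-\bar g\|_{C^1}\|W\|_{C^1}\le C\eta^2t^{-1/2}$. Hence $\|\operatorname{Ric}(g_t)+\lambda g_t\|_\infty\geq c\eta t^{-1/2}$.

(c) Take $\varphi(s)=\sin\log(1+s^2)$. Since $|\varphi'(s)|\le C/(1+|s|)$, we have $\varphi_t(s)-\varphi(-2\rho t)\to0$ uniformly for $|s|\le C\sqrt t$. By (23), any points $z_t$ with $\operatorname{dist}(o,z_t)\le C\sqrt t$ satisfy

$$u(g_t(z_t))=\eta\,\varphi(-2\rho t)B+O(\eta^2)+o(1).$$

For small $\eta$ this has no limit as $t\to\infty$. Taking $z_t=o$ shows that $g_t(o)$ does not converge.

Now take $z_t=\psi_t(o)$, which is allowed by (22). The map $\psi_t$ commutes with $\iota$, so $z_t$ has coordinate $x=0$. It also commutes with left translations by $N$. So its differential at $o$, written in the frame, sends $Y\in\mathfrak v$ to $\operatorname{Ad}_{z_t^{-1}}Y=y(z_t)^{-1}Y$. Since $u$ is scale invariant,

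$$u\big((\psi_t^*g_t)(o)\big)=u(g_t(z_t)).$$

The map $u$ is continuous on all inner products. Therefore $(\psi_t^*g_t)(o)$ does not converge to an inner product. ∎
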